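\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

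\title[Smoothed analysis of ergodic optimization]{Smoothed analysis of ergodic optimization: optimal orbits of hyperbolic systems are almost surely periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ergodic optimization is a one-player mean-payoff game in which the graph is replaced by a chaotic dynamical system. On a finite graph, some optimal play ends in a cycle. On a chaotic system this can fail, but Hunt and Ott conjectured in 1996 that it holds for almost every payoff function.

Contreras proved the topological counterpart of this conjecture for expanding maps. The probabilistic statement was known for shift functions with super-exponentially decaying memory, and for analytic expanding maps of the circle.

We prove it for H\"older and Lipschitz functions on subshifts of finite type, and for H\"older, Lipschitz and $C^1$ functions over expanding maps and Axiom~A diffeomorphisms in any dimension. The result is quantitative. If an arbitrary function is perturbed by noise of size $\rho$, then with probability $1-\delta$ its unique optimal orbit has period polynomial in $1/\rho$ and $1/\delta$. The probabilistic part of the proof is the translation argument that Loff and Skomra recently used for finite mean-payoff games.
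\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Ergodic optimization and mean-payoff games}

Let $T\colon X\to X$ be a continuous map of a compact metric space, and let $f\colon X\to\R$ be continuous. A player chooses $x\in X$ and receives the long-run average of $f$ along the orbit of $x$. The best possible payoff is
\[
\beta(f)\coloneqq\max_\mu\int f\,d\mu ,
\]
where $\mu$ ranges over the $T$-invariant Borel probability measures. A measure that attains the maximum is called \emph{maximizing}. See \cite{Bochi,Jenkinson} for surveys.

If $T$ is the full shift and $f$ depends on finitely many symbols, this is a one-player mean-payoff game on a de Bruijn graph. Some maximizing measure is then the uniform measure $\mu_O$ on a periodic orbit $O$. For general Lipschitz functions this is false, as one sees by taking $f=-d(\cdot,K)$ for a closed invariant set $K$ without periodic points. Hunt and Ott \cite{HO1,HO2} conjectured that such examples are exceptional: for almost every payoff function, the optimal orbit of a chaotic system should be periodic, and its period should usually be low.

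In a Banach space $V$ of functions, ``almost every'' is understood in the sense of Hunt, Sauer and Yorke \cite{HSY}. A Borel set $P\subseteq V$ is \emph{prevalent} if there is a random element $\xi$ of $V$, with tight law, such that $f_0+\xi\in P$ almost surely for \emph{every} $f_0\in V$. The conjecture is therefore a question of smoothed analysis \cite{ST}: an adversary picks $f_0$, and then noise is added.

\subsection{Two meanings of ``typical'' and the previous results}

Yuan and Hunt \cite{YH} proposed a topological version of the conjecture, which asks for an open and dense set of functions. After work of Bressaud and Quas \cite{BQ}, Morris \cite{Morris08}, and Quas and Siefken \cite{QS}, it was proved by Contreras \cite{Contreras} for Lipschitz functions and expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended it to a class of hyperbolic systems and to $C^1$ functions. These theorems do not imply prevalence, since an open dense set can have small probability.

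Less was known about the probabilistic version. Bousch \cite{Bousch00} settled it for the translates of the cosine over the doubling map. Bochi and Zhang \cite{BZ} proved prevalence on the full shift, in spaces of functions whose dependence on the $k$th symbol decays extremely fast. Ding, Li and Zhang \cite{DLZ} relaxed the decay, but it must still be faster than every exponential, which excludes the H\"older spaces. Gao, Shen and Zhang \cite{GSZ} proved the conjecture for $C^r$ functions over real-analytic expanding maps of the circle. Morris \cite{Morris21} showed in great generality that uniqueness of the maximizing measure is prevalent. To our knowledge, prevalence of periodicity was open for H\"older functions even on the full shift with two symbols.

\subsection{Our two main results}

We say that $f\in V$ is \emph{locked} if there is a periodic orbit $O$ such that $\mu_O$ is the only maximizing measure of every function in some neighborhood of $f$.

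\begin{theorem}[first main theorem]\label{thm:first}
Let $T$ be a subshift of finite type, a $C^1$ expanding map of a closed manifold, or an Axiom~A diffeomorphism of a closed manifold. Let $V$ be the space of $\alpha$-H\"older functions for some $0<\alpha\le1$ or, in the last two cases, the space of $C^1$ functions. Then the locked functions form an open and prevalent subset of $V$.
\end{theorem}

We do not treat $C^r$ functions with $r>1$. Theorem~\ref{thm:first} follows from a quantitative statement, which also addresses the prediction that the period is low. The noise $\xi$ is a sum of bump functions of all scales with independent Laplace coefficients; see \eqref{eq:noise}.

\begin{theorem}[second main theorem]\label{thm:second}
Let $(X,d,T)$ be hyperbolic in the sense of Assumption~\ref{as:hyp}. There is a constant $C$ such that the following holds whenever $\Lip(f_0)\le1$ and $\rho,\delta\in(0,1]$. With probability at least $1-\delta$, the function $f=f_0+\rho\xi$ has a unique maximizing measure, which is supported on a periodic orbit of period at most $(2/(\rho\delta))^C$. On the same event, this is also the unique maximizing measure of $f+\varphi$ whenever
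\[
\Lip(\varphi)\le\exp\Bigl(-C\log^2\frac{2}{\rho\delta}\Bigr).
\]
\end{theorem}

In particular, every $1$-Lipschitz function is within distance $\eps\le1$ of a function that is locked on an orbit of period at most $(2/\eps)^C$. This is a polynomial form of the theorem of Contreras. The polynomial dependence of the period on $1/\rho$ is unavoidable (Example~\ref{ex:sharp}).

\subsection{Our results versus the Loff--Skomra paper}

Loff and Skomra \cite{LS} study mean-payoff games on a finite graph. They split the space of weights into cones, one for each pair of policies, and find for each cone a short vector that moves it into its own interior. A log-Lipschitz density loses only a small \emph{fraction} of the mass of each cone under this translation. Since the cones are disjoint, the total loss is small, however many cones there are. (They credit the use of log-Lipschitz noise to work on the simplex method, such as \cite{DH}.)

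In a finite game the cones cover almost the whole space. In our setting, that statement is the conjecture itself. Discretizing $X$ does not help, because the margin obtained from \cite{LS} is smaller than the discretization error. We therefore apply the translation argument to other cells, and use it for a different purpose.

\begin{description}
\setlength\itemsep{0.4em}
\item[Contribution 1] We define a condition number for an arbitrary Lipschitz function. Let $\eta_n$ be the amount by which the best orbit of period at most $n$ falls short of $\beta(f)$. Roughly, $f$ is well conditioned if, for every $n$, the maximizing measures are concentrated within distance $\eta_n$ of that orbit, up to polynomial factors.

\item[Contribution 2] We prove that a well-conditioned function is locked on a short orbit. On one hand, $\eta_n$ is either zero or at least $\exp(-O(\log^2n))$. On the other hand, an entropy argument shows that $\eta_n\le\exp(-\exp(\Omega(\sqrt{\log n})))$. So $\eta_n$ vanishes for large $n$.

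\item[Contribution 3] We prove that perturbed functions are well conditioned. The cell of an orbit $O$ consists of the functions for which $O$ is the best short orbit and is almost optimal. It is moved into itself by raising the bumps that touch $O$. There may be exponentially many orbits of period at most $n$, but the translation costs only a factor proportional to $n$.
\end{description}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the background and defines the noise. Section~\ref{sec:cond} defines the condition number. Sections~\ref{sec:lower} and~\ref{sec:upper} prove the two bounds on $\eta_n$, and Section~\ref{sec:period} combines them. Section~\ref{sec:prob} contains the translation argument and the proofs of the main theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic systems}

\begin{assumption}\label{as:hyp}
The metric space $(X,d)$ is nonempty and compact, has diameter at most $1$, and is doubling: every ball is covered by a bounded number of balls of half the radius. The map $T\colon X\to X$ is $\Lambda$-Lipschitz, with $\Lambda\ge2$. There are $C_0\ge1$ and $\theta,r_0\in(0,1)$ with the following properties.
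\begin{enumerate}
\item[(H1)] If $d(T^ix,T^iy)\le r_0$ for $0\le i\le m$, then for all these $i$ we have
\[
d(T^ix,T^iy)\le C_0\theta^{\min(i,m-i)}\bigl(d(x,y)+d(T^mx,T^my)\bigr).
\]
\item[(H2)] If a cyclic sequence $(x_i)_{i\in\Z/n\Z}$ satisfies $d(Tx_i,x_{i+1})\le r\le r_0$ for all $i$, then there is $y\in X$ with $T^ny=y$ and $d(T^iy,x_i)\le C_0r$ for all $i$.
\end{enumerate}
\end{assumption}

After rescaling the metric, these properties are standard for one-sided and two-sided subshifts of finite type and for $C^1$ expanding maps. They hold on every locally maximal hyperbolic set of a diffeomorphism \cite[Theorem~6.4.15 and Proposition~6.4.16]{KH}. This includes the nonwandering set of an Axiom~A diffeomorphism, which carries all of its invariant measures. The assumption survives the replacement of $d$ by $d^\alpha$, so H\"older functions are a special case of Lipschitz functions.

The letter $C$ denotes constants that depend only on the system and on the constant $D$ of Section~\ref{sec:noise}. Its value can change between occurrences. Logarithms are natural, and $\|f\|\coloneqq\|f\|_\infty+\Lip(f)$. The \emph{loss} of an invariant measure is
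\[
\loss_f(\mu)\coloneqq\beta(f)-\int f\,d\mu\ \ge0 ,
\]
and we write $\loss_f(O)$ for $\loss_f(\mu_O)$.

\subsection{Preliminaries on sub-actions and periodic orbits}

The next lemma plays the role of the bias of a mean-payoff game. It is known as the Ma\~n\'e--Conze--Guivarc'h lemma \cite{Bousch11,SuT}. We include a proof, along the lines of \cite{SuT}, that uses only Assumption~\ref{as:hyp}.

\begin{lemma}\label{lem:mane}
For every Lipschitz $f$ there is a function $g\ge0$ with $\Lip(g)\le C\Lip(f)$ such that $\loss_f(\mu)=\int g\,d\mu$ for every invariant $\mu$. In particular, $g$ vanishes on the support of every maximizing measure.
\end{lemma}

\begin{proof}
We may assume that $\Lip(f)\le1$ and $\beta(f)=0$, so that $|f|\le1$. For a sequence $(x_i)$, put $e_i\coloneqq d(Tx_i,x_{i+1})$. Fix $m$ with $C_0\theta^m\le\frac14$, and $r_1>0$ with $(C_0+2m\Lambda^{2m})r_1\le r_0$.

First let $(x_i)$ be cyclic, with all $e_i\le r_1$. Take $y$ from (H2), and put
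\[
d_i\coloneqq d(x_i,T^iy),\qquad E_i\coloneqq\Lambda^{2m}(e_{i-m}+\dots+e_{i+m-1}).
\]
For $2m$ steps, the orbit of $x_{i-m}$ stays within $E_i$ of the sequence, and hence within $r_0$ of the orbit of $y$. By (H1),
\[
d_i\le E_i+\tfrac14(d_{i-m}+d_{i+m}+E_i).
\]
Summing over $i$ gives $\sum d_i\le C_1\sum e_i$ with $C_1=8m\Lambda^{2m}$. The sum of $f$ over a periodic orbit is nonpositive, so $\sum f(x_i)\le C_1\sum e_i$.

Next let $x_0,\dots,x_n$ be a path with all $e_i\le r_1/2$. Partition $X$ into $N$ sets of diameter at most $r_1/2$. Cut the path into at most $N$ consecutive blocks, each of which runs up to the last visit to the set in which it starts. If we delete the last point of a block, what remains is empty or is a cyclic sequence of the previous kind. Hence $\sum f(x_i)\le C_1\sum e_i+C_2$ with $C_2=N(1+C_1)$.

Finally, we cut an arbitrary path wherever $e_i>r_1/2$, and obtain $\sum f(x_i)\le C_3\sum e_i+C_2$ with $C_3=C_1+2C_2/r_1$. Therefore
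\[
u(x)\coloneqq\sup\Bigl\{\sum_{i<n}\bigl(f(x_i)-C_3e_i\bigr)\colon n\ge1,\ x_n=x\Bigr\}
\]
is finite. It is $C_3$-Lipschitz and satisfies $u\circ T\ge u+f$. Take $g=u\circ T-u-f$.
\end{proof}

The \emph{gap} of a periodic orbit is the least distance between two distinct points of the orbit. The gap of a fixed point is infinite. The next two lemmas are standard in this area; compare \cite{YH,Contreras,HLMXZ}.

\begin{lemma}\label{lem:follow}
Let $O$ have period $p$, and let $0<r\le r_0$ satisfy $(\Lambda+1)r<\gap(O)$.
\begin{enumerate}
\item If $d(T^ix,O)\le r$ for $0\le i\le m$, then there is $y\in O$ with $d(T^ix,T^iy)\le2C_0\theta^{\min(i,m-i)}$ for all these $i$.
\item For every invariant $\mu$ and every Lipschitz $\varphi$,
\[
\Bigl|\int\varphi\,d\mu-\int\varphi\,d\mu_O\Bigr|\le Cp\Lip(\varphi)\,\mu\{x\colon d(x,O)>r\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $y_i\in O$ within $r$ of $T^ix$. Then $d(Ty_i,y_{i+1})\le(\Lambda+1)r$, so $Ty_i=y_{i+1}$. Now apply (H1).

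(2) We may assume that $\Lip(\varphi)\le1$ and $\int\varphi\,d\mu_O=0$, so that $|\varphi|\le1$. Suppose that $b$ of the points $x,\dots,T^{N-1}x$ are farther than $r$ from $O$. The other points form at most $b+1$ runs. By (1), the sum of $\varphi$ over a run is within $C$ of a sum over consecutive points of $O$. The latter is at most $p$ in absolute value. Thus $|\sum_{i<N}\varphi(T^ix)|\le b+(b+1)(p+C)$. Integrate, divide by $N$, and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{lem:split}
If $O$ has period at most $n$ and $\gap(O)\le r_0$, then some orbit $O'$ of period at most $n/2$ satisfies $\loss_f(O')\le n\loss_f(O)+C\Lip(f)\gap(O)$.
\end{lemma}

\begin{proof}
Two closest points cut $O$ into two arcs. Applying (H2) to the shorter arc gives an orbit $O'$ all of whose points are within $C_0\gap(O)$ of $O$. The function $g$ of Lemma~\ref{lem:mane} is nonnegative, so it is at most $n\loss_f(O)$ on $O$. The bound on $\Lip(g)$ gives the claim.
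\end{proof}

\subsection{Partitions and the noise}\label{sec:noise}

For real $\ell\ge1$, let $\cP_\ell$ be the Voronoi partition of a maximal $\frac12e^{-\ell}$-separated subset of $X$, with ties broken in a fixed order. Its cells are Borel sets of diameter at most $e^{-\ell}$. The doubling property gives two facts:
\begin{enumerate}
\item[(P1)] for fixed $A$, a set of diameter at most $Ae^{-\ell}$ meets a bounded number of cells of $\cP_\ell$;
\item[(P2)] $\cP_\ell$ has at most $e^{C\ell}$ cells.
\end{enumerate}

For every integer $\ell\ge1$ we also fix a partition of unity $(\psi_{\ell,j})_j$ on $X$. We require, for some constant $D\ge1$, that it has at most $e^{D\ell}$ members, that $\Lip(\psi_{\ell,j})\le De^\ell$, that each set $\{\psi_{\ell,j}>0\}$ has diameter at most $e^{-\ell}$, and that each point lies in at most $D$ of these sets. For instance, take a maximal $\frac14e^{-\ell}$-separated set $(z_j)$ and divide the functions $\max\{0,\frac12e^{-\ell}-d(\cdot,z_j)\}$ by their sum.

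Let the coefficients $\omega_{\ell,j}$ be independent, with density $\frac12e^{-|t|}$. The noise is
\begin{equation}\label{eq:noise}
\xi\coloneqq\sum_{\ell\ge1}\ell^{-3}e^{-\ell}\sum_j\omega_{\ell,j}\psi_{\ell,j}.
\end{equation}
The $\ell$th term has norm at most $C\ell^{-3}\max_j|\omega_{\ell,j}|$, and this maximum has mean at most $1+D\ell$. Hence the series almost surely converges absolutely in norm, and $\E\|\xi\|\le C$.

\section{A condition number for Lipschitz functions}\label{sec:cond}

Two fixed points of $T^n$ at distance at most $\Lambda^{-n}r_0$ coincide, by (H1). So there are finitely many orbits of each period. We fix an enumeration of all periodic orbits.

\begin{definition}[$\eta_n$, $O_n$, $F_{O,\ell}$]
Given $f$, let $\eta_n$ be the least loss of an orbit of period at most $n$, and let $O_n$ be the first orbit that attains it. If there is no orbit of period at most $n$, we put $\eta_n=\infty$. For a periodic orbit $O$, let
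\[
F_{O,\ell}\coloneqq\{x\in X\colon d(x,O)>e^{-\ell}\}.
\]
\end{definition}

\begin{definition}[Condition number $\Delta(f)$]
The \emph{condition number} of $f$ is the least $\Delta\ge\max\{2,\Lip(f)\}$ such that, for all integers $n,\ell,k\ge1$ and every invariant $\mu$,
\begin{align}
\eta_n\le e^{-k}\quad&\Longrightarrow\quad\mu(F_{O_n,\ell})\le\Delta\,(n\ell k)^5e^\ell\bigl(\loss_f(\mu)+e^{-k}\bigr),\label{eq:C1}\\
\eta_n=0\quad&\Longrightarrow\quad\mu(F_{O_n,\ell})\le\Delta\,(n\ell)^5e^\ell\loss_f(\mu).\label{eq:C2}
\end{align}
If there is no such number, we put $\Delta(f)=\infty$.
\end{definition}

Until the end of the proof of Theorem~\ref{thm:det}, we fix $f$ with $\Delta(f)<\infty$, a maximizing measure $\mu^*$, and the function $g$ of Lemma~\ref{lem:mane}. We put $s\coloneqq\max\{s_0,\log\Delta(f)\}$, where $s_0$ is a sufficiently large constant. Thus $\Lip(g)\le Ce^s$ and $s\le C\log\Delta(f)$. For integers $1\le\ell\le k$, condition \eqref{eq:C1} gives
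\begin{equation}\label{eq:conc}
\eta_n\le e^{-k}\quad\Longrightarrow\quad\mu^*(F_{O_n,\ell})\le e^sn^5k^{10}e^{\ell-k}.
\end{equation}

\section{A positive loss cannot be too small}\label{sec:lower}

If $O_n$ is almost optimal but not optimal, we show that it passes very close to itself. We can then halve its period at a small cost. Repeated halving at a closest return is the method of \cite{HLMXZ}; here the condition number supplies the close returns.

\begin{proposition}\label{prop:lower}
If $n\ge1$ and $\eta_n>0$, then $\eta_n\ge\exp\bigl(-C(s+\log n)^2\bigr)$.
\end{proposition}

\begin{proof}
For $n\ge0$ with $\eta_n>0$, put $k_n\coloneqq\max\{1,\lfloor\log(1/\eta_n)\rfloor\}$. This sequence is nondecreasing and $k_0=1$. We claim that, for $n\ge1$,
\begin{equation}\label{eq:halving}
k_n\le k_{\lfloor n/2\rfloor}+C(s+\log n+\log k_n).
\end{equation}
Write $k=k_n$, $\sigma=s+\log n+\log k$ and $b=\lceil A\sigma\rceil$, where $A$ is a large constant. The claim is clear if $k\le2b$. Otherwise $e^{-k-1}<\eta_n\le e^{-k}$, and $\ell\coloneqq k-b$ is large enough that $(\Lambda+1)e^{-\ell}\le r_0$.

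Choose a positive integer $m\le C(k+s)$ with $2C_0\theta^m\Lip(g)\le e^{-k-1}$. Since $2m+n+1\le Ce^\sigma$, inequality \eqref{eq:conc} gives
\[
\mu^*(F_{O_n,\ell})\le e^{10\sigma-b}<\frac1{2m+n+1}.
\]
By invariance, some $x\in\supp\mu^*$ satisfies $d(T^ix,O_n)\le e^{-\ell}$ for all $0\le i\le2m+n$.

Suppose that $\gap(O_n)>(\Lambda+1)e^{-\ell}$. We apply Lemma~\ref{lem:follow}(1) and look at the times $m\le i\le m+n$. Every point of $O_n$ is then within $2C_0\theta^m$ of $\supp\mu^*$, where $g$ vanishes. This gives $\eta_n\le e^{-k-1}$, a contradiction. Hence $\gap(O_n)\le(\Lambda+1)e^{-\ell}$, and Lemma~\ref{lem:split} gives
\[
\eta_{\lfloor n/2\rfloor}\le ne^{-k}+Ce^{s+b-k}\le e^{2b-k}.
\]
This proves \eqref{eq:halving}.

Applying \eqref{eq:halving} at most $1+\log_2n$ times, we get $k_n\le C(1+\log n)(s+\log n+\log k_n)$. Since $\log k_n\le2\sqrt{k_n}$, it follows that $k_n\le C(s+\log n)^2$.
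\end{proof}

\section{Finding almost optimal orbits using entropy}\label{sec:upper}

For finite Borel partitions, we write $H(\cQ)$ for the Shannon entropy with respect to $\mu^*$, and $I(\cQ;\cQ')\coloneqq H(\cQ)+H(\cQ')-H(\cQ\vee\cQ')$. For real $\ell\ge1$ and real $k$, put
\[
H(\ell)\coloneqq H(\cP_\ell),\qquad L(k)\coloneqq\log\min\{n\colon\eta_n\le e^{-k}\}.
\]
The function $L$ is nondecreasing. By (P1),
\begin{equation}\label{eq:mono}
H(\ell')\le H(\ell)+C\qquad\text{for }1\le\ell'\le\ell .
\end{equation}
We shall bound each of $H$ and $L$ in terms of the other, and deduce that both grow very slowly. The first lemma is an entropy version of a counting argument of Bressaud and Quas \cite{BQ}.

\begin{lemma}\label{lem:girth}
Let $Y_1,Y_2$ be identically distributed random variables with finite range and mutual information $I$. The digraph whose edges are the pairs $(a,b)$ with $\Prob(Y_1=a,Y_2=b)>0$ has a cycle of length at most $e^{I+2}$. Here a loop counts as a cycle.
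\end{lemma}

\begin{proof}
Every value of positive probability has an outgoing edge to another such value, so there is a cycle. Let $N+1$ be the least length of a cycle. We may assume that $N\ge1$. Let $(Y_i)$ be the stationary Markov chain with the given two-step law.

The values $Y_1,\dots,Y_N$ are distinct and induce an acyclic subgraph. An acyclic graph has at most one Hamiltonian path, so the set of these values determines their order. Let $Z$ list the same values in an independent uniformly random order. Then $Z$ determines both the path and the permutation, and each coordinate of $Z$ has the law of $Y_1$. Therefore
\[
N H(Y_1)\ge H(Z)=H(Y_1,\dots,Y_N)+\log N!\ge N H(Y_2\mid Y_1)+N(\log N-1).
\]
Thus $N\le e^{I+1}$ and $N+1\le e^{I+2}$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $\cQ$ be a finite Borel partition, and let $j\ge0$ and $m\ge1$ be integers. Suppose that $\diam T^j(Q)\le e^{-\ell}\le r_0$ for every $Q\in\cQ$. Then
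\[
L(\ell-2s)\le I(\cQ;T^{-m}\cQ)+\log m+2 .
\]
In particular, $L(\ell-2s)\le H(\ell)+2$ for all $\ell\ge s$.
\end{lemma}

\begin{proof}
Write $I=I(\cQ;T^{-m}\cQ)$. Lemma~\ref{lem:girth} gives a cyclic sequence of at most $e^{I+2}$ cells $Q_a$, together with points $x_a\in Q_a\cap T^{-m}Q_{a+1}\cap\supp\mu^*$. Concatenate the segments $T^jx_a,\dots,T^{j+m-1}x_a$. The result is a cyclic sequence in $\supp\mu^*$ whose jumps are at most $e^{-\ell}$. By (H2), some orbit of period at most $me^{I+2}$ lies within $C_0e^{-\ell}$ of $\supp\mu^*$. Its loss is at most $C_0\Lip(g)e^{-\ell}\le e^{2s-\ell}$. For the last claim, take $\cQ=\cP_\ell$, $j=0$ and $m=1$.
\end{proof}

The condition number gives a bound in the opposite direction, at almost the same scale.

\begin{lemma}\label{lem:entropy}
If $k\ge\ell\ge1$ and $k-\ell\ge20(s+L(k)+\log k)$, then $H(\ell)\le L(k)+C$.
\end{lemma}

\begin{proof}
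Let $n=e^{L(k)}$ and $F=F_{O_n,\lceil\ell\rceil}$. Applying \eqref{eq:conc} to $\lceil\ell\rceil$ and $\lfloor k\rfloor$, we get
\[
\mu^*(F)\le e^{s+2}n^5k^{10}e^{\ell-k}\le1/\ell .
\]
The set $X\setminus F$ meets at most $Cn$ cells of $\cP_\ell$, by (P1). Conditioning on the partition $\{F,X\setminus F\}$ and using (P2), we obtain $H(\ell)\le\log2+\log(Cn)+C\ell\,\mu^*(F)$.
\end{proof}

Hyperbolicity shows that if the entropy grows after scale $\ell$, then there are short orbits at scale $\ell$.

\begin{lemma}\label{lem:refine}
There is a constant $q\in(1,2]$ such that, for all $\ell\ge s$,
\[
L(\ell-2s)\le2H(\ell)-H(q^2\ell)+\log\ell+C .
\]
\end{lemma}

\begin{proof}
Let $m=\lfloor\ell/(4\log\Lambda)\rfloor$. Since $\ell\ge s_0$, we have $1\le m\le\ell/2$ and $\Lambda^{2m}e^{-\ell}\le r_0$. Moreover, $\theta^me^{-\ell}\le e^{-q^2\ell}$ for a suitable constant $q\in(1,2]$.

Two points in the same cell of $\cP_\ell\vee T^{-2m}\cP_\ell$ stay within $r_0$ of each other for $2m$ steps. By (H1), their images under $T^m$ are at distance at most $2C_0e^{-q^2\ell}$. Invariance and (P1) now give
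\[
H(q^2\ell)=H(T^{-m}\cP_{q^2\ell})\le H(\cP_\ell\vee T^{-2m}\cP_\ell)+C=2H(\ell)-I(\cP_\ell;T^{-2m}\cP_\ell)+C .
\]
It remains to apply Lemma~\ref{lem:close} to $\cP_\ell$, with $j=0$ and step $2m$.
\end{proof}

To start an induction, we need one scale of order $s$ at which the entropy is small.

\begin{lemma}\label{lem:start}
For every $\gamma>0$ there is $C_\gamma$ such that, if $s\ge C_\gamma$, then some $\ell_*\in[s/\gamma,C_\gamma s]$ satisfies $H(\ell_*)\le\gamma\ell_*$.
\end{lemma}

\begin{proof}
Put $c=\frac14\log(1/\theta)$ and $\eps=c\min\{\frac1{200},\frac\gamma6\}$. Fix a finite Borel partition $\cA$ into sets of diameter at most $r_0$, and let $\cA^m=\bigvee_{0\le i<m}T^{-i}\cA$. The numbers $a_j=2^{-j}H(\cA^{2^j})$ are nonincreasing and lie in $[0,\log|\cA|]$. Hence some $m=2^j$ with $s/\eps\le m\le C_\eps s$ satisfies
\[
I(\cA^m;T^{-m}\cA^m)=2m(a_j-a_{j+1})\le\eps m .
\]
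The estimates below hold once $s$, and hence $m$, is large in terms of $\eps$.

By (H1), the image of a cell of $\cA^m$ under $T^{m/2}$ has diameter at most $2C_0\theta^{m/2-1}\le e^{-cm}$. For $k=cm-2s$, Lemma~\ref{lem:close} gives $L(k)\le\eps m+\log m+2\le2\eps m$. Let $\ell_*=cm/2$. Then $\ell_*\ge s/\gamma$ and
\[
k-\ell_*\ge(c/2-2\eps)m\ge80\eps m\ge20(s+L(k)+\log k).
\]
Lemma~\ref{lem:entropy} gives $H(\ell_*)\le3\eps m\le\gamma\ell_*$.
\end{proof}

\begin{proposition}\label{prop:upper}
For every $k\ge1$ we have $L(k)\le C(s+\log^2k)$.
\end{proposition}

\begin{proof}
Let $\gamma$ be a small constant, take $\ell_*$ from Lemma~\ref{lem:start}, and put $\ell_j=q^{j-2}\ell_*$ and $H_j=H(\ell_j)$ for $j\ge0$. Note that $\ell_j\ge\ell_*/4\ge s/(4\gamma)$. We prove by induction that
\begin{equation}\label{eq:ind}
H_j\le2\gamma\ell_*+C_4\log^2\ell_j ,
\end{equation}
for a constant $C_4$ that depends neither on $\gamma$ nor on $s_0$. By \eqref{eq:mono}, each of $H_0,H_1,H_2$ is at most $\gamma\ell_*+C$.

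Let $J\ge1$, and suppose that \eqref{eq:ind} holds up to $J+1$. For $1\le j\le J$ put $k_j=\ell_j-2s$. Lemma~\ref{lem:close} gives $L(k_j)\le H_j+2$, so
\[
2s+20(s+L(k_j)+\log k_j)\le C\gamma\ell_j+C(C_4+1)\log^2\ell_j\le\ell_j-\ell_{j-1}.
\]
The last inequality holds if we choose first $\gamma$ small and then $s_0$ large. Lemma~\ref{lem:entropy} therefore applies, and $H_{j-1}\le L(k_j)+C$. Together with Lemma~\ref{lem:refine}, this gives
\[
H_{j+2}-H_j\le H_j-H_{j-1}+\log\ell_j+C .
\]
We sum over $1\le j\le J$. Both sides telescope, and we obtain
\[
H_{J+2}\le H_1+H_2-H_0+(H_J-H_{J+1})+J(\log\ell_J+C).
\]
Here $H_J-H_{J+1}\le C$ by \eqref{eq:mono}, and $J\le\log\ell_J/\log q$. None of these constants involves $C_4$, $\gamma$ or $s_0$. So \eqref{eq:ind} holds for $J+2$ if $C_4$ is large enough.

Finally, let $j$ be the least index with $\ell_j\ge k+2s$. Then $\ell_j\le C(k+s)$ and $L(k)\le H_j+2$. Since $\ell_*\le Cs$, the proposition follows from \eqref{eq:ind}.
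\end{proof}

\section{The period is bounded by the condition number}\label{sec:period}

\begin{theorem}\label{thm:det}
If $\Delta(f)<\infty$, then there is an orbit $O$ of period at most $\Delta(f)^C$ such that $\mu_O$ is the unique maximizing measure of $f+\varphi$ whenever $\Lip(\varphi)\le\exp(-C\log^2\Delta(f))$.
\end{theorem}

\begin{proof}
Let $k=As^2$ for a constant $A\ge3$, and let $n=e^{L(k)}$. Proposition~\ref{prop:upper} gives $\log n\le Cs\log^2A$, with $C$ independent of $A$. If $\eta_n>0$, then Proposition~\ref{prop:lower} gives $As^2\le Cs^2\log^4A$, which is false for large $A$. We fix such an $A$. Then $\eta_n=0$ for some $n\le e^{Cs}$.

Let $p$ be the least such $n$, and let $O=O_p$. By \eqref{eq:C2}, a maximizing measure gives no mass to any of the sets $F_{O,\ell}$. Hence $\mu_O$ is the only maximizing measure of $f$.

If $\gap(O)\le r_0$, then $p\ge2$ and $\eta_{\lfloor p/2\rfloor}>0$. In this case Proposition~\ref{prop:lower} and Lemma~\ref{lem:split} give
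\[
e^{-Cs^2}\le\eta_{\lfloor p/2\rfloor}\le Ce^s\gap(O).
\]
So in every case there is a positive integer $\ell\le Cs^2$ with $e^{-\ell}\le r_0$ and $(\Lambda+1)e^{-\ell}<\gap(O)$. By Lemma~\ref{lem:follow}(2) and \eqref{eq:C2}, every invariant $\mu$ satisfies
\[
\Bigl|\int\varphi\,d\mu-\int\varphi\,d\mu_O\Bigr|\le Cp\Lip(\varphi)\,\mu(F_{O,\ell})\le e^{Cs^2}\Lip(\varphi)\loss_f(\mu).
\]
If $e^{Cs^2}\Lip(\varphi)<1$ and $\mu\ne\mu_O$, it follows that $\int(f+\varphi)\,d\mu<\int(f+\varphi)\,d\mu_O$. Since $s\le C\log\Delta(f)$, this proves the theorem.
\end{proof}

\begin{example}\label{ex:sharp}
Consider the one-sided shift on two symbols, with $d(x,y)=2^{-i}$ if $x$ and $y$ first differ at position $i\ge0$. A de Bruijn sequence gives an orbit $O$ of period $p=2^m$ with $\gap(O)\ge2/p$. Let $f_0=-d(\cdot,O)$ and $r=1/(2p)$. Then $\loss_{f_0}(\mu)\ge r\,\mu\{d(\cdot,O)>r\}$.

By Lemma~\ref{lem:follow}(2), the measure $\mu_O$ remains the unique maximizing measure under all perturbations with Lipschitz constant at most $1/(Cp^2)$. If $\rho$ is a small constant multiple of $p^{-2}$, then $\rho\xi$ is such a perturbation with probability at least $\frac34$. Hence the period in Theorem~\ref{thm:second} can be of order $\rho^{-1/2}$.
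\end{example}

\section{Probabilistic analysis of the condition number}\label{sec:prob}

Fix $f_0$ with $\Lip(f_0)\le1$, and fix $\rho\in(0,1]$. Let $\Omega$ be the set of coefficient sequences $\omega$ for which \eqref{eq:noise} converges absolutely, and write $f_\omega=f_0+\rho\xi$. The set $\Omega$ has probability one and is preserved by changing finitely many coordinates. The events below are Borel, because $\beta$ and the loss of each orbit depend continuously on $f$.

The following is the translation argument of Loff and Skomra \cite[Proposition~8.3]{LS}. We state it for events that need not cover the space.

\begin{proposition}\label{prop:shift}
Let $A_1,\dots,A_N\subseteq\Omega$ be disjoint events. Suppose that for each $i$ there is a finitely supported vector $v_i$ with $A_i+v_i\subseteq A_i$ and $\|v_i\|_1\le\eps$. Then
\[
\Prob\Bigl(\bigcup_i\bigl(A_i\setminus(A_i+v_i)\bigr)\Bigr)\le\eps .
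\]
\end{proposition}

\begin{proof}
Translation by $v_i$ changes the joint dens of the coordinates in the support of $v_i$ by a factor of at least $e^{-\eps}$. Hence $\Prob(A_i+v_i)\ge e^{-\eps}\Prob(A_i)$, and so $\Prob(A_i\setminus(A_i+v_i))\le\eps\Prob(A_i)$. The probabilities $\Prob(A_i)$ sum to at most $1$.
\end{proof}

\begin{lemma}\label{lem:margin}
Fix integers $n,\ell\ge1$ and real numbers $\tau\ge0$ and $t>0$. Outside an event of probability at most $Dnt$, the function $f=f_\omega$ has the following property. If $\eta_n\le\tau$, then every invariant $\mu$ satisfies
\[
\mu(F_{O_n,\ell})\le\frac{\ell^3e^\ell}{\rho t}\bigl(\loss_f(\mu)+\tau\bigr).
\]
\end{lemma}

\begin{proof}
For each orbit $O$ of period at most $n$, consider the cell
\[
A_O\coloneqq\{\omega\in\Omega\colon O_n(f_\omega)=O\text{ and }\eta_n(f_\omega)\le\tau\}.
\]
These cells are disjoint. Let $J$ be the set of indices $j$ such that $\psi_{\ell,j}$ is positive at some point of $O$. Let $v_O$ be equal to $t$ on the coordinates $(\ell,j)$ with $j\in J$, and to zero elsewhere. Then $\|v_O\|_1\le Dnt$ and
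\[
f_{\omega+v_O}=f_\omega+ah,\qquad\text{where }a=\rho t\ell^{-3}e^{-\ell}\text{ and }h=\sum_{j\in J}\psi_{\ell,j}.
\]
We have $0\le h\le1$, with $h=1$ on $O$ and $h=0$ on $F_{O,\ell}$.

Adding $ah$ raises the average on $O$ by exactly $a$, and raises the average of any invariant measure by at most $a$. So $O$ remains the first best orbit of period at most $n$, and its loss does not increase. This shows that $A_O+v_O\subseteq A_O$. By Proposition~\ref{prop:shift}, outside an event of probability at most $Dnt$, every $\omega$ that lies in some $A_O$ also lies in $A_O+v_O$.

For such an $\omega$ we can write $f=f'+ah$ with $\loss_{f'}(O)\le\tau$. Then every invariant $\mu$ satisfies
\[
-\loss_f(\mu)\le\int f\,d\mu-\int f\,d\mu_O\le\tau-a\int(1-h)\,d\mu\le\tau-a\,\mu(F_{O,\ell}).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:cond}
For $0<\delta\le1$, we have $\Delta(f_0+\rho\xi)\le C/(\rho\delta)$ with probability at least $1-\delta$.
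\end{theorem}

\begin{proof}
For all $n,\ell,k\ge1$, apply Lemma~\ref{lem:margin} with $\tau=e^{-k}$ and $t=\delta/(20Dn^3\ell^2k^2)$. For all $n,\ell\ge1$, apply it also with $\tau=0$ and $t=\delta/(20Dn^3\ell^2)$. The exceptional events have total probability at most
\[
\frac\delta{20}\Bigl(\bigl(\tfrac{\pi^2}6\bigr)^3+\bigl(\tfrac{\pi^2}6\bigr)^2\Bigr)<\frac\delta2 .
\]
Outside them, \eqref{eq:C1} and \eqref{eq:C2} hold with $\Delta=20D/(\rho\delta)$. By Markov's inequality, $\Lip(f_\omega)\le1+2\E\|\xi\|/\delta$ with probability at least $1-\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Combine Theorems~\ref{thm:cond} and~\ref{thm:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
The set of locked functions is open by definition. Let $X$ be the whole space in the first two cases, and the nonwandering set in the third. We equip $X$ with the metric $d^\alpha$, taking $\alpha=1$ if $V=C^1$. Then Assumption~\ref{as:hyp} holds, and restriction to $X$ is a bounded map from $V$ to the Lipschitz functions on $X$.

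On a manifold, we choose $(\psi_{\ell,j})_j$ to be a smooth partition of unity of the whole manifold. We take it with bounded overlap, supports of Riemannian diameter at most $e^{-\ell/\alpha}$, and gradients of size at most $Ce^{\ell/\alpha}$. Its members have norm at most $Ce^\ell$ in $V$, and their restrictions to $X$ meet the requirements of Section~\ref{sec:noise}. In all cases, therefore, \eqref{eq:noise} almost surely converges in $V$. Its law is tight, since it is carried by the closed span of the countably many functions $\psi_{\ell,j}$.

Given any $f_0\in V$, choose $\rho\in(0,1]$ such that $\rho f_0$ is $1$-Lipschitz on $X$. Letting $\delta\to0$ in Theorem~\ref{thm:second}, we see that $\rho f_0+\rho\xi$ is almost surely locked. Hence so is $f_0+\xi$.
\end{proof}

\section{Conclusion and future work}

We proved that periodic optimization is prevalent for hyperbolic maps in the H\"older, Lipschitz and $C^1$ classes, with a polynomial bound on the period. Several questions remain.

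\medskip\noindent\textbf{1.} Is periodic optimization prevalent in $C^r$, for $r>1$ and in every dimension? Smoother noise must be weaker at small scales. Inequality \eqref{eq:conc} then holds only at a much coarser scale, while Sections~\ref{sec:lower} and~\ref{sec:upper} both need the two scales to be close.

\medskip\noindent\textbf{2.} For fixed $f_0$ and $\rho$, Theorem~\ref{thm:second} bounds the probability that the period exceeds $p$ by a negative power of $p$. Hunt and Ott \cite{HO2} observed exponential decay in particular families. What is the true tail for a general $f_0$?

\medskip\noindent\textbf{3.} Our bound on the locking radius is quasi-polynomial in $\rho\delta$. Can it be made polynomial, and can the optimal orbit be computed in smoothed polynomial time?

\medskip\noindent\textbf{4.} It would be interesting to extend the result to hyperbolic flows, and to two-player games over expanding maps.

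\end{document}
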